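# On the Cauchy Problem for Kaluza–Klein Bubbles of Nonpositive Mass

Claude

*Autonomous unpublished manuscript*

## Preface

A Kaluza–Klein bubble is a five dimensional vacuum spacetime whose extra circle shrinks smoothly to a point along a 2-sphere. Its mass can be negative, and then it cannot settle down to a black string. Corley and Jacobson suggested in 1994 that such a bubble expands forever, as Witten's bubble of nothing does. One later numerical study indicated a naked singularity instead, and another found none.

We settle the question in the symmetry class in which it was raised. Every spherically symmetric bubble of nonpositive mass, homogeneous along the circle, evolves without singularities, expands exponentially, and converges to Witten's solution. The data may be arbitrarily large. The starting point is that the bubble is the axis of a 2+1 dimensional problem. As in Gudapati's work on self-gravitating wave maps, the mass at infinity then controls the local energy at the axis, and the Morawetz multiplier $r\partial_r$ has a favourable sign.

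### Conventions

Positive constants $C,\delta$ depend only on the data and may change from line to line. We write $X\lesssim Y$ for $X\le CY$, and $X\approx Y$ when both inequalities hold. Subscripts $u,v,s,r,\rho$ denote partial derivatives. The round metric of $S^2$ is $d\omega^2$. Lengths are scaled so that the circle has length $2\pi$ at infinity.

# 1 Introduction

## 1.1 Preliminaries and Definitions

Consider smooth vacuum initial data on $\Sigma=\mathbb R^2\times S^2$, invariant under $O(2)\times SO(3)$. Their future maximal globally hyperbolic development [5] has the metric
$$g=g_{\mathcal Q}+a^2d\omega^2+c^2d\theta^2,\qquad \theta\in\mathbb R/2\pi\mathbb Z,$$
where $a$ and $c$ are functions on the two dimensional quotient $\mathcal Q$. The *bubble* is the timelike curve $\Gamma=\{c=0\}$. Smoothness of $g$ requires $|\nabla c|_g=1$ on $\Gamma$.

We use null coordinates $(u,v)$ with $\Sigma=\{u+v=0,\ v\ge0\}$ and $\Gamma\subset\{u=v\}$. Then $\mathcal Q$ is a relatively open past subset of $\{u+v\ge0,\ u\le v\}$. The curves $u=\text{const}$ are the outgoing cones, and the curves $v=\text{const}$ are the ingoing rays. The cone $u=0$ is called $\mathcal C_0$.

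Away from $\Gamma$, put
$$\hat g=c\,(g_{\mathcal Q}+a^2d\omega^2),\qquad r=a\sqrt c,\qquad \phi=\tfrac12\log c .$$
The vacuum equations become the spherically symmetric Einstein–scalar field system
$$\mathrm{Ric}(\hat g)=6\,d\phi\otimes d\phi,\qquad \Box_{\hat g}\phi=0. \tag{1.1}$$
The Hawking mass $m$ is defined by $A:=|\nabla r|^2_{\hat g}=1-2m/r$. Where $r_v>0>r_u$, let $L=r_v^{-1}\partial_v$ and $\underline L=r_u^{-1}\partial_u$, and define
$$q=rL\phi,\qquad \underline q=r\underline L\phi,\qquad h=L(r\phi)=\phi+q,\qquad p=rLh .$$

### The Cauchy Problem

We call the data *asymptotically flat with mass $M$* if the following hold at the infinite end of $\Sigma$.

- $r\to\infty$, $r_v>0>r_u$, and $m\to M\in\mathbb R$.
- The radial tangent vector of $\Sigma$, normalised by $r$, is $\vartheta L+(1-\vartheta)\underline L$ with $\vartheta\to\frac12$.
- $\phi=O(r^{-1/2})$, $h=O(r^{-3/2})$ and $p=O(r^{-1/2})$.

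The basic examples are the time symmetric data of Brill and Horowitz [3]:
$$F\,d\theta^2+\frac{da^2}{F}+a^2d\omega^2,\qquad F=1-\frac{2a_0(1-a_0)}{a}-\frac{a_0^2(2a_0-1)}{a^2},\qquad a\ge a_0 .$$
Here $r\phi$ is analytic in $1/r$ near infinity, so $h=O(r^{-2})$, and (2.4) below gives $p=O(r^{-2})$. The mass is $M=\frac12a_0(1-a_0)$, which is negative for $a_0>1$. The value $a_0=\frac12$ gives the static bubble. The value $a_0=1$ gives Witten's bubble [19],
$$g_W=\cosh^2\!x\,\big(-d\tau^2+dx^2+\cosh^2\!\tau\,d\omega^2\big)+\tanh^2\!x\,d\theta^2 . \tag{1.2}$$

## 1.2 Background and Overview of Previous Results

### Bubbles of negative mass

Witten [19] found (1.2) as the decay product of the Kaluza–Klein vacuum. Brill and Pfister [4] constructed bubble data of negative mass, and Brill and Horowitz [3] showed that the mass is unbounded below. The question of their evolution has two parts.

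**(B1) Absence of singularities.** A bubble of negative mass does not form a naked singularity.

**(B2) Expansion.** It expands forever, as Witten's bubble does.

Corley and Jacobson [8] computed the initial acceleration of the Brill–Horowitz bubbles. It points outward when $M<0$, which led them to expect (B1) and (B2). The simulations of Shinkai and Shiromizu [17] suggested a naked singularity. Those of Sarbach and Lehner [15] found none, even for negative mass bubbles that begin by contracting.

To our knowledge neither statement has been proved, even for small perturbations of (1.2). Bachelot [2] treats linear waves on (1.2). The nonlinear stability theorem of Huneau, Stingo and Wyatt [13] concerns the Kaluza–Klein vacuum, which has no bubble.

### Regularity at an axis

For equivariant self-gravitating wave maps in 2+1 dimensions, Gudapati [12] showed that energy does not concentrate. He used a divergence-free energy current, related to Thorne's C-energy [18], to turn the mass at infinity into local bounds. He then applied Morawetz multipliers, among them $r\partial_r$. Andersson, Gudapati and Szeftel [1] went on to prove global regularity.

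For negative cosmological constant, Cicortas [7] proved a mass gap for scalar fields in 2+1 dimensions. Dold [11], following Dafermos and Holzegel, showed that negative mass excludes horizons for five dimensional data in which a circle collapses on a 2-sphere.

We take the two devices above from [12]. The variable $h$ and its equation along ingoing rays are due to Christodoulou [6]. Weighted radial averages are used to control derivatives at the centre in [14]. Two things are specific to the present problem. The sign of the mass turns Christodoulou's equation into one with a maximum principle, and the Morawetz identity forces growth rather than decay.

## 1.3 Overview of Results

The proof has five steps.

1. Monotonicity gives $m\le0$ everywhere. The equation for $h$ then obeys a maximum principle, and we compare $h$ with an explicit self-similar profile of width $\ell$.
2. Regularity at $\Gamma$ relates the local energy to a redshift factor $\kappa$ between the bubble and infinity. The mass at infinity bounds $\kappa$ below. This proves (B1).
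3. The multiplier $r\partial_r$ gives $\kappa\gtrsim\ell$.
4. This bound implies that the energy within distance $\ell$ of the axis stays bounded. The relation in step 2 then improves it to $\kappa\approx\ell^3$.
5. With $\kappa$ this large, the difference between $h$ and the profile decays. This proves (B2).

**Theorem 1.1 (Fate of bubbles of nonpositive mass).** *Consider smooth, asymptotically flat, $O(2)\times SO(3)$ invariant vacuum data on $\mathbb R^2\times S^2$ with $M\le0$. Their future maximal development has the following properties.*

*(i) $\mathcal Q=\{u+v\ge0,\ u\le v\}$. Every ingoing ray reaches the bubble, and $r\to\infty$ on every outgoing cone. Moreover $a\to\infty$ along every future inextendible causal curve, and the spacetime is future $C^2$-inextendible.*

*(ii) The proper time $t$ along $\Gamma$ is unbounded. For some $\alpha>0$, the radius of the bubble satisfies*
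$$a=\alpha e^{t}\big(1+O(e^{-t/2})\big),\qquad \frac1a\frac{da}{dt}=1+O(e^{-t/4}).$$

*(iii) There are coordinates $(\tau,x)$ which identify the future of $\mathcal C_0$ with $\{x\ge0,\ \tau-x\ge\log4\}$, and in which*
$$|g-g_W|\le Ce^{-(\tau-x)/4}$$
*for large $\tau-x$, uniformly in $x$. The norm is that of the Riemannian metric $g_W+2\cosh^2\!x\,d\tau^2$.*

*(iv) The Bondi time $U$ has a finite supremum $U_\infty$. As $U\to U_\infty$, the Bondi mass is asymptotic to $-\frac1{64}(U_\infty-U)^{-3}$.*

Thus null infinity is cut off, as it is for (1.2), by the arrival of the bubble and not by a singularity. The static bubble, of mass $\frac18$, shows that (ii)–(iv) fail without a restriction on the data.

# 2 The Reduced Einstein Equations

## 2.1 Field Equations

Where $r_v>0>r_u$, use Bondi coordinates $(s,r)$, with $s$ an increasing function of $u$:
$$\hat g=-G\Big(\frac Wr\,ds^2+2\,ds\,dr\Big)+r^2d\omega^2 .$$
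Then $L=\partial_r$ and $A=W/(rG)$. The system (1.1) gives
$$rG_r=3q^2G,\qquad W_r=G,\qquad 2r(r\phi_s)_r=(Wq)_r. \tag{2.1}$$
Introduce
$$D=\partial_s-\frac W{2r}\partial_r=-\frac W{2r}\underline L,\qquad b=\frac{W-rG}{2r^2}=-\frac{mG}{r^2}. \tag{2.2}$$
The operator $D$ differentiates towards the future along ingoing rays. From (2.1), and by exchanging the two null directions,
$$Lm=\tfrac32Aq^2,\qquad \underline Lm=\tfrac32A\underline q^2. \tag{2.3}$$
These identities say that $m$ is the potential of a divergence-free energy current, the counterpart of $\mathbf P_{\mathbf X_1}$ in [12].

Since $q_r=h_r-q/r$, the wave equation in (2.1) reads
$$Dh=-bq,\qquad\text{equivalently}\qquad r\underline Lh=(1-A^{-1})(h-\phi). \tag{2.4}$$
Differentiating in $r$ and using $b_r=-2b/r-G_r/(2r)$ gives
$$Dp=-3b\,(p-q)-\frac G{2r}\,(p-3q^3). \tag{2.5}$$
When $b\ge0$, this equation relaxes $p$ towards a convex combination of $q$ and $3q^3$. Hence, along an ingoing ray, $|p|$ is bounded by the maximum of its initial value and the earlier values of $|q|$ and $3|q|^3$.

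In null coordinates, the equation $W_r=G$ takes the form
$$\partial_u\log r_v=-\frac{r_u}{r}\,(1-A^{-1}). \tag{2.6}$$

## 2.2 Monotonicity of Mass

From now on the hypotheses of Theorem 1.1 are in force.

**Lemma 2.1.** *On $\mathcal Q\setminus\Gamma$ we have $r_v>0>r_u$ and $m\le M\le0$. In particular $A\ge1$ and $b\ge0$.*

*Proof.* Move inward along $\Sigma$ from infinity. While $r_v>0>r_u$, the normalised tangent is a convex combination of $L$ and $\underline L$. By (2.3), $m\le M$, and so $A\ge1$. Since $A$ is a positive multiple of $-r_ur_v$, neither derivative can vanish. The same argument applies along each ingoing ray from $\Sigma$, and these rays cover $\mathcal Q\setminus\Gamma$. ∎

We use the standard extension principle away from the centre [9]. Suppose that a smooth spherically symmetric solution of (1.1) is given on a compact characteristic rectangle with its future vertex removed, and that $r>0$ and $r_v>0>r_u$ there. Then the solution extends smoothly to the vertex.

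**Lemma 2.2.** *Let $u_\Gamma\in(0,\infty]$ be the supremum of $u$ on $\Gamma$. Then $\mathcal Q=\{u+v\ge0,\ u\le v,\ u<u_\Gamma\}$, and $r\to\infty$ on every outgoing cone.*

*Proof.* As $\mathcal Q$ is a past set, it contains no point with $u\ge u_\Gamma$. Suppose that a point with $u<u_\Gamma$ is missing. Among the missing points in its causal past, choose one that minimises $u+v$. It lies neither on $\Sigma$ nor on the diagonal, so it contradicts the extension principle.

By (2.6), $r_v$ is nondecreasing in $u$. On $\Sigma$ we have $r_v\,dv=\vartheta\,dr$, whose integral diverges. The last claim follows. ∎

**Lemma 2.3.** *In the region $\{u\le0,\ v\ge1\}$ we have $|\phi|+|p|\lesssim r^{-1/2}$ and $|h|\lesssim r^{-3/2}$.*

*Proof.* By (2.3), $m(0,1)\le m\le0$ in this region. Hence $\int\underline q^2dr\le C$ along each ingoing ray. Integrate $\underline L\phi=\underline q/r$ from $\Sigma$. The Cauchy–Schwarz inequality gives $|\phi|\lesssim r^{-1/2}$.

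In (2.4) we have $0\le(1-A^{-1})/r\lesssim r^{-2}$, and the term containing $h$ damps in the direction of decreasing $r$. Therefore
$$|h|\lesssim r^{-3/2}+\int_r^\infty y^{-5/2}dy\lesssim r^{-3/2}.$$
So $|q|\lesssim r^{-1/2}$, and (2.5) bounds $p$. ∎

## 2.3 Coordinates at the Bubble

Let $\rho=r^2=a^2c$. Then $(u,\rho)$ are smooth coordinates on $\mathcal Q\cap\{u\ge0\}$, up to and including $\Gamma$. Fix $s\in[0,s_\Gamma)$ by requiring $s=0$ on $\mathcal C_0$ and $W=1$ on $\Gamma$. Write
$$g=-4a^{-4}e^{\mathcal E}\big(W\,ds^2+ds\,d\rho\big)+a^2d\omega^2+c^2d\theta^2. \tag{2.7}$$
The functions $W$, $\mathcal E$ and $\psi:=\log a=\log r-\phi$ are smooth in $(s,\rho)$. The regularity condition $|\nabla c|_g=1$ says that $\mathcal E=0$ on $\Gamma$.

Put $\eta=r\psi_r=1-q$. Comparing (2.7) with $\hat g$ and using (2.1), we get
$$G=4r^3a^{-6}e^{\mathcal E}=4c^3r^{-3}e^{\mathcal E},\qquad \mathcal E=3\int_0^r\eta^2\,\frac{dy}y=6\int_0^\rho\psi_\rho^2\,\rho\,d\rho. \tag{2.8}$$
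So $\mathcal E$ is the energy of $\psi$ on the cone, viewed as a radial wave in 2+1 dimensions. On $\Gamma$ we have $q=\underline q=p=1$. Since $G$ increases with $r$,
$$0\le W-1\le rG,\qquad D\rho=-W\le-1. \tag{2.9}$$

For $j\ge0$ define the averages
$$\langle F\rangle_j(r)=(2j+1)\int_0^1\xi^{2j}F(\xi r)\,d\xi,$$
and the operators $\mathcal L_jF=DF+b\,(F-\langle F\rangle_j)$. Because $r\phi$ and $rq$ vanish on $\Gamma$, we have $\phi=\langle h\rangle_0$ and $q=\langle p\rangle_0$.

Let $z=(1-p)/r^2$. It is smooth in $(s,\rho)$, and $\langle z\rangle_1=3\eta/r^2$. Equations (2.4) and (2.5) become
$$\mathcal L_0h=0,\qquad \mathcal L_1z=\frac G{2r^3}\,(2-p-3q^3). \tag{2.10}$$

# 3 Global Regularity

## 3.1 A Maximum Principle

Let $\Delta$ denote a region $s_0\le s\le s_1$ bounded by $\Gamma$ and an ingoing ray.

**Lemma 3.1.** *Let $0\le\beta\le W/(2\rho)$. Let $F$ be bounded below on $\Delta$ and continuous for $r>0$. For $s>s_0$, let it be $C^1$ in $r>0$ and integrable in $r$. If*
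$$DF+\beta(F-\langle F\rangle_j)\ge0\quad\text{and}\quad F(s_0,\cdot)\ge0,$$
*then $F\ge0$ on $\Delta$.*

*Proof.* The operator maps $-\log\rho$ to $W/\rho-2\beta/(2j+1)\ge0$. Let $\rho_1=\max_\Delta\rho$ and
$$F_\varepsilon=F+\varepsilon\big(1+s-s_0+\log(\rho_1/\rho)\big).$$
The operator applied to $F_\varepsilon$ is at least $\varepsilon$. Also $F_\varepsilon$ is positive at $s=s_0$ and near $\Gamma$. At a first zero we would have $DF_\varepsilon\le0$ and $F_\varepsilon-\langle F_\varepsilon\rangle_j\le0$, a contradiction. Let $\varepsilon\to0$. ∎

By Lemma 2.1, this applies to $\mathcal L_j$.

## 3.2 The Self-Similar Profile

Let $\mathcal L_j^0$ be the operator $\mathcal L_j$ with $W=1$ and $G=0$. Then
$$\mathcal L_jF=\mathcal L_j^0F-\frac1{2r^2}\Big[(W-1)\,rF_r+(rG-W+1)\,(F-\langle F\rangle_j)\Big]. \tag{3.1}$$
By (2.9), both coefficients in the bracket are nonnegative, and their sum is $rG$. Hence *a solution of $\mathcal L_j^0F=0$ which decreases in $r$ satisfies $\mathcal L_jF\ge0$.*

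For $\lambda\ge0$ define
$$q_*=\sqrt{\frac\lambda{\lambda+r^2}},\qquad \phi_*=-\operatorname{arsinh}\frac{\sqrt\lambda}r,\qquad h_*=\phi_*+q_*,\qquad z_*=\frac{1-q_*^3}{r^2}.$$
Direct differentiation gives
$$r\partial_r\phi_*=q_*,\qquad r\partial_rh_*=q_*^3,\qquad \partial_\lambda h_*=-\frac{q_*^3}{2\lambda},\qquad \phi_*\le h_*\le0. \tag{3.2}$$
If $\lambda=s+\text{const}$, then $\mathcal L_0^0h_*=0$ and $\mathcal L_1^0z_*=0$. The function $z_*$ decreases in $r$, and $z_*\approx(\lambda+r^2)^{-1}$. So (3.1) gives
$$-\frac G{2r}\le\mathcal L_0h_*\le0,\qquad 0\le\mathcal L_1z_*\le\frac{CG}{r^3}. \tag{3.3}$$

We put
$$\ell=\sqrt{1+s}.$$
Starred functions are evaluated at $\lambda=\ell^2$ unless another value of $\lambda$ is displayed.

**Lemma 3.2.** *For $0\le s<s_\Gamma$,*
$$h_*-C(\ell+r)^{-3/2}\le h\le C(\ell+r)^{-3/2},\qquad |\phi|+|q|\lesssim\operatorname{arsinh}(\ell/r). \tag{3.4}$$

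*Proof.* The function $-2\partial_\lambda h_*=\sqrt\lambda\,(\lambda+r^2)^{-3/2}$ is positive, decreases in $r$, and solves $\mathcal L^0_0F=0$. The same is true of the superposition
$$Y=\int_0^\infty\frac{\sqrt{\ell^2+\sigma}}{(\ell^2+\sigma+r^2)^{3/2}}\,\sigma^{-3/4}\,d\sigma .$$
Hence $\mathcal L_0Y\ge0$. As a function of $(\ell,r)$, $Y$ is homogeneous of degree $-\frac32$, and it is continuous and positive on the closed unit quarter circle. So $Y\approx(\ell+r)^{-3/2}$.

By Lemma 2.3 and smoothness at $\Gamma$, $|h-h_*|\le CY$ at $s=0$. Apply Lemma 3.1 to $h-h_*+CY$ and to $CY-h$. This proves the first assertion. The second follows from $\phi=\langle h\rangle_0$, $q=h-\phi$ and $\langle Y\rangle_0\lesssim(\ell+r)^{-1}$. ∎

## 3.3 Mass at Infinity and Local Energy

By (2.1) and (3.4), $G$ has a finite limit as $r\to\infty$ on each cone. Define
$$\kappa(s)=\frac1{G(s,\infty)},\qquad N=\kappa G\le1,\qquad \mu(s)=-2\lim_{r\to\infty}m(s,r).$$
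The Bondi mass is $-\mu/2$, and the Bondi time is given by $dU=ds/\kappa$. By (2.3) and Lemma 2.1, $\mu$ is nonnegative and nondecreasing. By (2.8),
$$4\kappa\,e^{\mathcal E}=N\,r^3c^{-3}. \tag{3.5}$$
So a lower bound on $\kappa$ is an upper bound on the local energy.

**Lemma 3.3.** *Let $I=\int_0^\infty(1-N)\,dr$. Then*

*(a) $\kappa=\mu+I$, and $I=3\int_0^\infty Nq^2dr\lesssim\ell$;*

*(b) for $r\ge2\kappa$, we have $N\ge\frac12$ and $-2m\le2\kappa$;*

*(c) $\kappa\ge e^{-4}$.*

*Proof.* We have
$$1-N\le\min\Big(1,\ 3\int_r^\infty q^2\,\frac{dy}y\Big)\lesssim\min(1,\ell^2/r^2).$$
Thus $I\lesssim\ell$, and integration by parts gives $I=\int rN_r\,dr=3\int Nq^2dr$. By (2.1) and (2.2),
$$-2mG=W-rG=1-\int_0^ryG_r\,dy. \tag{3.6}$$
Letting $r\to\infty$ proves (a).

Since $N$ increases, $r(1-N)\le I\le\kappa$. Also (3.6) gives $-2m\le\kappa/N$. This proves (b).

At $r=2\kappa$, the Cauchy–Schwarz inequality gives
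$$\phi^2\le\frac1r\int_r^\infty q^2dy\le\frac{2I}{3r}\le1 .$$
As $\mathcal E\ge0$ and $c=e^{2\phi}$, (3.5) yields $4\kappa\le8\kappa^3e^6$. This proves (c). ∎

A lower bound on $\kappa$ also gives the upper barrier for $h$ which is missing from Lemma 3.2.

**Lemma 3.4.** *Suppose that $\kappa\ge k$ on $[s_0,s_1]$. Suppose also that $h(s_0,\cdot)\le h_*(\lambda_0,\cdot)+K$ for some $\lambda_0\ge0$. Put $S=s_1-s_0$. Then, for all $r$,*
$$h(s_1,r)\le h_*(\lambda_0+S,r)+K+\frac{2\sqrt S}k+\frac S{k^2}.$$

*Proof.* We have $G\le1/k$, so
$$|Dr|\le\frac1{2r}+\frac1{2k}. \tag{3.7}$$
Follow the ingoing ray backward from $(s_1,r_1)$. By (2.9), $r^2\ge s_1-s$ on it. Hence (3.7) shows that it stays in $r\le R:=r_1+\sqrt S+S/(2k)$.

Next, $\mathcal L_0(-r)=(W+rG)/(4r)\ge1/(4r)$. By (3.3), the function
$$F=h_*(\lambda_0+s-s_0,r)+K+\frac2k(R-r)-h$$
satisfies $\mathcal L_0F\ge0$. It is nonnegative at $s_0$. It is bounded below, because $h_*-\log r$ is bounded below and $h-\log r$ is bounded on the region. Apply Lemma 3.1 and evaluate at $(s_1,r_1)$. ∎

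Taking $s_0=0$, $\lambda_0=1$ and $k=e^{-4}$, and using (3.4), we obtain
$$|h-h_*|\le C(1+s). \tag{3.8}$$

## 3.4 Absence of Singularities

**Proposition 3.5.** *We have $s_\Gamma=\infty$ and $u_\Gamma=\infty$.*

*Proof.* Suppose that $s_\Gamma<\infty$. By (3.7), every ingoing ray which starts far enough out on $\mathcal C_0$ stays in a compact interval of $r\ge1$ for $s<s_\Gamma$. Hence $u_\Gamma<\infty$. Fix such a ray $v=v_1>u_\Gamma$, and let $\Delta$ be the region between it and $\Gamma$, with $0\le s<s_\Gamma$.

*Bounds of order zero.* Put $f=(r\psi)_r=\log r+1-h$. By (3.8), the functions $f$, $\psi=\langle f\rangle_0$ and $\eta=f-\psi$ are bounded on $\Delta$. By (2.8) and $G\le e^4$, the energy $\mathcal E$ is bounded on the outer ray. It increases with $r$, so it is bounded on $\Delta$.

*Higher derivatives.* In the coordinates $(s,\rho)$, the equations are
$$f_s-Wf_\rho+W\psi_\rho=-W_\rho(1-\eta),\qquad W_\rho=2\rho\,e^{\mathcal E-6\psi},\qquad \mathcal E_\rho=3\eta\,\psi_\rho. \tag{3.9}$$
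Let $f^{(j)}=\partial_\rho^jf$. Differentiating $f=\psi+2\rho\psi_\rho$ gives
$$(2j+1)\,\partial_\rho^j\psi=\langle f^{(j)}\rangle_j,\qquad \partial_\rho^{j+1}\psi=\frac{f^{(j)}-\langle f^{(j)}\rangle_j}{2\rho}.$$
So, for $j\ge1$,
$$Df^{(j)}+\frac W{2\rho}\big(f^{(j)}-\langle f^{(j)}\rangle_j\big)=\sum_{i=1}^j\binom ji\,\partial_\rho^iW\,\partial_\rho^{j-i+1}\eta-\partial_\rho^j\big(W_\rho(1-\eta)\big).$$

Assume that the derivatives of $f$ of order less than $j$ are bounded. By (3.9), $\partial^i_\rho W$ is then bounded for $i\le j$. Also $\partial_\rho^{j+1}W$ is affine in $\partial_\rho^j\psi$ with bounded coefficients. The right side is therefore at most $C_j(1+\sup|f^{(j)}|)$, where the supremum is over the current cone in $\Delta$. Lemma 3.1 and Grönwall's inequality bound $f^{(j)}$. By induction all $\rho$-derivatives are bounded, and (3.9) bounds all mixed derivatives.

*Continuation.* The coordinate $v$ solves $Dv=0$, and $u=v|_\Gamma$. So the change from $(s,\rho)$ to $(u,v)$ and its inverse have bounded derivatives of all orders on $\Delta$. Write $g_{\mathcal Q}=\Omega^2(-dT^2+dX^2)$, with $T=(u+v)/2$ and $X=(v-u)/2$. Then $a$, $c$ and $\Omega$ have bounded derivatives of all orders, and $a$ and $\Omega$ are bounded below.

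For $T<u_\Gamma$ the metric $g$ is smooth. So $a$ and $\Omega$ are even in $X$, while $c$ is odd and $c_X=\Omega$ at $X=0$. It follows that, for a small fixed $X_0$, the data induced on $\{T=T_n,\ X\le X_0\}$ converge smoothly, in Cartesian coordinates on the disc, as $T_n\uparrow u_\Gamma$. Their local developments exist for a uniform time, and they embed in the maximal development. For large $n$ they contain the point $(u_\Gamma,u_\Gamma)$, a contradiction.

Thus $s_\Gamma=\infty$. By (2.9), every ingoing ray reaches $\Gamma$ at a finite value of $s$. Hence $u_\Gamma=\infty$. ∎

# 4 Expansion of the Bubble

## 4.1 The Morawetz Estimate

We now use the multiplier $r\nabla r/|\nabla r|^2$. In polar coordinates it is $r\partial_r$, the vector field $\mathbf X_3$ of [12]. Its flux through $\Gamma$ does not vanish, and this flux drives the expansion.

**Proposition 4.1.** *There is $\delta>0$ such that $\kappa\ge\delta\ell$ for all $s\ge0$.*

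*Proof.* Put $V=W/r=AG$, so that $rb=(V-G)/2$. We have $D\phi=-V\underline q/(2r)$ and $r\phi_s=V(q-\underline q)/2$. The wave equation therefore gives
$$Dq=-bq+\frac{V\underline q}{2r},\qquad (V\underline q)_r=-\frac{Vq}r .$$
Multiply these by $2rq$ and $-r\underline q$ respectively, and add:
$$\partial_s(rq^2)-\tfrac12\big(W(q^2+\underline q^2)\big)_r=-V(q-\underline q)^2+\tfrac12G\,(q^2+\underline q^2). \tag{4.1}$$
Since $V\ge G$, the right side is at most
$$\tfrac32Gq^2-\tfrac12G(\underline q-2q)^2\le\tfrac32Gq^2 .$$
The energy identities (2.3), with $L-\underline L=2V^{-1}\partial_s$, give
$$V\underline q^2=Vq^2+\tfrac23\,r\,\partial_s\log A. \tag{4.2}$$

Fix $s_1$ and a radius $R\ge8\sup_{[0,s_1]}\kappa$. Let $\chi=1$ on $[0,R]$, $\chi=1-\log(r/R)$ on $[R,eR]$, and $\chi=0$ beyond. Integrate (4.1) against $\chi$. The boundary term on $\Gamma$ is $\frac12W(q^2+\underline q^2)=1$. Using (4.2) on $[R,eR]$, we find
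$$\frac d{ds}\int\chi\,rq^2dr+1\le\frac32\int_0^\infty Gq^2dr+\int_R^{eR}AGq^2dr+\frac13\frac d{ds}\int_R^{eR}r\log A\,dr .$$
By Lemma 3.3(a), $\int_0^\infty Gq^2dr=I/(3\kappa)\le\frac13$. By Lemma 3.3(b), $A\le\frac54$ for $r\ge R$. The first two terms on the right therefore total at most $\frac12+\frac5{12}=\frac{11}{12}$.

Integrate over $[0,s_1]$. For $r\ge R$ we have $0\le r\log A\le-2m\le2\kappa$. By (3.4), $\int\chi\,rq^2dr\lesssim\log(2+R)$ at $s=0$. We obtain
$$\frac{s_1}{12}\le2R\,\kappa(s_1)+C\log(2+R). \tag{4.3}$$

Suppose that $\kappa(s_1)\le\ell(s_1)$, since otherwise there is nothing to prove. As $\mu$ is nondecreasing, for $s\le s_1$ we have
$$\kappa(s)=\mu(s)+I(s)\le\kappa(s_1)+C\ell(s_1)\le C\ell(s_1).$$
So we may take $R=C\ell(s_1)$. Then (4.3) gives $\kappa(s_1)\gtrsim\ell(s_1)$ for large $s_1$. Lemma 3.3(c) covers bounded $s_1$. ∎

## 4.2 Non-Concentration of Energy at the Bubble

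**Lemma 4.2.** *For all $s\ge0$,*
$$|h-h_*|+|\phi-\phi_*|\le C,\qquad |q|\lesssim q_*,\qquad |p|\lesssim q_*^{1/2},\qquad \frac G{r^3}\lesssim\frac1{\kappa\ell^3}.$$

*Proof.* For large $s$, apply Lemma 3.4 on $[s/2,s]$ with $\lambda_0=0$ and $k=\delta\ell/2$. By (3.4) we may take $K=C$. By (3.2), $|\partial_\lambda h_*|\le1/(2\lambda)$. This gives $h\le h_*+C$. Together with (3.4) and (3.8), it bounds $|h-h_*|$ for all $s$. Averaging bounds $|\phi-\phi_*|$ and $|q-q_*|$. With (3.4), we get $|q|\lesssim q_*$.

The function $q_*$ increases towards the future along ingoing rays. At $s=0$ we have $|p|\lesssim q_*^{1/2}$, by Lemma 2.3. The bound on $p$ now follows from (2.5).

The last bound is immediate for $r\ge\ell$, as $G\le1/\kappa$. The bound on $\phi$ gives
$$a\approx re^{-\phi_*}=\ell+\sqrt{\ell^2+r^2}. \tag{4.4}$$
For $r\le\ell$, (2.8) and the monotonicity of $\mathcal E$ then give $G/r^3\lesssim G(s,\ell)/\ell^3\le1/(\kappa\ell^3)$. ∎

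**Lemma 4.3.** *Let $s\ge1$. Put $k=\inf_{[s/2,s]}\kappa$ and $B=\sup_r|p-q_*^3|(s/2,r)$. Then*
$$\sup_r|z-z_*|(s,r)\lesssim\ell^{-2}\big(B+\ell/k\big).$$

*Proof.* By (2.10), (3.3) and Lemma 4.2, $|\mathcal L_1(z-z_*)|\le C/(k\ell^3)$ on $[s/2,s]$. At time $s/2$ we have $|z-z_*|\le B/r^2=Bz_*(0,r)$. For $s'\in[s/2,s]$, apply Lemma 3.1 to
$$B\,z_*(s'-s/2,r)+\frac{C(s'-s/2)}{k\ell^3}\pm(z-z_*).$$
Finally use $z_*(s/2,r)\lesssim\ell^{-2}$. ∎

**Proposition 4.4.** *For $s\ge1$, we have $\mathcal E(s,\ell)\le C$ and $\kappa\approx\ell^3$.*

*Proof.* In Lemma 4.3 we have $B\le C$ and $k\gtrsim\ell$. Hence $|z|\lesssim\ell^{-2}$, and
$$|\eta|=\tfrac13r^2|\langle z\rangle_1|\lesssim r^2/\ell^2 .$$
By (2.8), $\mathcal E(s,\ell)\le C$. At $r=\ell$, Lemma 4.2 gives $c\approx1$ and $N=\exp(-3\int_\ell^\infty q^2\,dr/r)\approx1$. Now evaluate (3.5) at $r=\ell$. ∎

## 4.3 Convergence to Witten's Bubble

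Define
$$\mathcal E_*=3\int_0^r(1-q_*)^2\,\frac{dy}y=3\log\frac{(1+q_*)^2}{4q_*}.$$

**Proposition 4.5.** *For large $s$, uniformly in $r$,*
$$|\phi-\phi_*|\lesssim\ell^{-1/2},\qquad \ell^2|z-z_*|+|\mathcal E-\mathcal E_*|\lesssim\ell^{-1/4},\qquad \kappa=16\,\ell^3\big(1+O(\ell^{-1/4})\big).$$

*Proof.* Let $s_0=\sqrt s$, so that $\ell(s_0)\approx\ell^{1/2}$. Apply Lemma 3.4 on $[s_0,s]$ with $\lambda_0=0$, $K\approx\ell^{-3/4}$ and $k\approx\ell^{3/2}$. Replacing $\lambda=s-s_0$ by $\ell^2$ changes $h_*$ by $O(\ell^{-1})$. With (3.4), we obtain
$$|h-h_*|+|\phi-\phi_*|+|q-q_*|\lesssim\ell^{-1/2}. \tag{4.5}$$

Next let $d=p-q_*^3$ and $\nu=3b+G/(2r)$. The profile satisfies
$$\Big(\partial_s-\frac1{2r}\partial_r\Big)q_*^3=-\frac3{2r^2}\,(q_*^3-q_*).$$
Subtract this from (2.5), using (2.9) and $|q|\lesssim q_*$:
$$Dd+\nu d=3b\,(q-q_*)+O(Gq_*/r).$$
Since $\nu\ge W/(2r^2)\ge1/(2r^2)$, the last term is $\nu\,O(\ell/\kappa)=\nu\,O(\ell^{-2})$. By (4.5), on $[s_0,s]$ the right side is at most $C\nu\,\ell(s_0)^{-1/2}$.

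Follow an ingoing ray backward from time $s$ to time $s_0$. There $r^2\ge s-s_0$, so $q_*\lesssim\ell(s)^{-1/2}$. Lemma 4.2 then gives $|d|\lesssim\ell(s)^{-1/4}$ at that point. Integrating forward along the ray, we get $|d|\lesssim\ell^{-1/4}$ at time $s$. Lemma 4.3 now proves the bound on $z-z_*$.

It follows that $|q-q_*|\lesssim\ell^{-1/4}r^2/\ell^2$, which bounds $\mathcal E-\mathcal E_*$ for $r\le\ell$. For $r\ge\ell$, the additional contribution is
$$3\int_\ell^r(q^2-q_*^2)\,\frac{dy}y-6\big[\phi-\phi_*\big]_\ell^r=O(\ell^{-1/2}),$$
by (4.5) and $|q|\lesssim q_*\le\ell/r$.

Finally, let $r\to\infty$ in (3.5). We have $N\to1$, $c\to1$ and $r^3e^{-\mathcal E_*}\to64\,\ell^3$. This gives the formula for $\kappa$. ∎

*Proof of Theorem 1.1.*

(i) The description of $\mathcal Q$ is Lemma 2.2 together with Proposition 3.5.

Consider a future inextendible causal curve. If $u\to\infty$ along it, then $a\gtrsim\ell\to\infty$ by (4.4). Otherwise $u$ is bounded. The curve leaves every compact set, so $v\to\infty$. Then $r\to\infty$, because $r_u<0$ and $r\to\infty$ on each cone. By Lemma 2.3 and (3.4), $\phi\to0$. Again $a=re^{-\phi}\to\infty$.

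For inextendibility we use the Killing field argument of Dafermos and Rendall [10]. In a future $C^2$ extension, some timelike geodesic would leave the spacetime in finite proper time, with curvature bounded in a parallel frame. The three generators of $SO(3)$ are Jacobi fields along it, so they would remain bounded. But the sum of their squared norms is $2a^2\to\infty$.

(ii) On $\Gamma$, Proposition 4.5 gives $a=2\ell\,(1+O(\ell^{-1/2}))$. By (2.7),
$$dt=2a^{-2}ds=\big(1+O(\ell^{-1/2})\big)\frac{d\ell}\ell .$$
Integration gives the formula for $a$. On $\Gamma$ we also have $z=2f_\rho$ and $\psi_\rho=f_\rho/3$, so (3.9) gives $\psi_s=z/3$. As $z_*=3/(2\ell^2)$ there,
$$\frac1a\frac{da}{dt}=\frac{a^2z}6=1+O(\ell^{-1/4}).$$

(iii) Define $x\ge0$ and $\tau$ by
$$\rho=\ell^2(e^{4x}-1),\qquad \tau=x+\log(4\ell).$$
Then $q_*=e^{-2x}$, and
$$e^{2\phi_*}=\tanh x,\qquad a_*:=re^{-\phi_*}=\tfrac12e^\tau\cosh x,\qquad e^{\mathcal E_*}=\cosh^6\!x .$$
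Since $1+s=\ell^2$ and $1+s+\rho=\ell^2e^{4x}$, we find
$$-4a_*^{-4}e^{\mathcal E_*}(ds^2+ds\,d\rho)=\cosh^2\!x\,(-d\tau^2+dx^2),$$
$$4a_*^{-4}e^{\mathcal E_*}ds^2=e^{-4x}\cosh^2\!x\,(d\tau-dx)^2 .$$
Moreover $0\le W-1\le r/\kappa\lesssim e^{2x}\ell^{-2}$, and $\cosh\tau=\frac12e^\tau(1+O(\ell^{-2}))$. Insert these relations and Proposition 4.5 in (2.7). The result is $|g-g_W|\lesssim\ell^{-1/4}$, where $\ell=\frac14e^{\tau-x}$.

(iv) By Proposition 4.5,
$$U_\infty-U=\int_s^\infty\frac{ds'}{\kappa}=\frac{1+o(1)}{8\ell}.$$
By Lemma 3.3(a), the Bondi mass is $-\frac12(\kappa-I)=-8\ell^3(1+o(1))$. Eliminating $\ell$ completes the proof. ∎

# 5 Outlook

To the future of $\mathcal C_0$, the argument uses only the decay in Lemma 2.3 and the sign of the Bondi mass of $\mathcal C_0$. It therefore also describes a bubble of positive initial mass, from the first outgoing cone that has this decay and nonpositive Bondi mass. The following questions are not settled here.

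**Open Problem 1.** Determine the evolution for $0<M<\frac18$. Numerically, the static bubble lies on the threshold between expansion and collapse to a black string [16]. The coefficient $b$ changes sign when the mass is positive, so Lemma 3.1 no longer applies.

**Open Problem 2.** Prove future completeness of all causal geodesics. Theorem 1.1 gives inextendibility and the completeness of the bubble, but it does not estimate the energy gained by a particle that crosses the bubble repeatedly.

**Open Problem 3.** Decide whether Witten's bubble remains an attractor in the presence of gauge fields, or under perturbations without symmetry.

## Bibliography

[1] L. Andersson, N. Gudapati, J. Szeftel, Global regularity for the 2+1 dimensional equivariant Einstein-wave map system, *Ann. PDE* 3 (2017).

[2] A. Bachelot, Waves in the Witten bubble of nothing and the Hawking wormhole, *Commun. Math. Phys.* 351 (2017).

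[3] D. Brill, G. T. Horowitz, Negative energy in string theory, *Phys. Lett. B* 262 (1991).

[4] D. Brill, H. Pfister, States of negative total energy in Kaluza–Klein theory, *Phys. Lett. B* 228 (1989).

[5] Y. Choquet-Bruhat, R. Geroch, Global aspects of the Cauchy problem in general relativity, *Commun. Math. Phys.* 14 (1969).

[6] D. Christodoulou, The problem of a self-gravitating scalar field, *Commun. Math. Phys.* 105 (1986).

[7] S. Cicortas, Weak cosmic censorship for the circularly symmetric Einstein-scalar field system in 2+1 dimensions, arXiv:2605.19143.

[8] S. Corley, T. Jacobson, Collapse of Kaluza–Klein bubbles, *Phys. Rev. D* 49 (1994).

[9] M. Dafermos, On naked singularities and the collapse of self-gravitating Higgs fields, *Adv. Theor. Math. Phys.* 9 (2005).

[10] M. Dafermos, A. D. Rendall, Inextendibility of expanding cosmological models with symmetry, *Class. Quantum Grav.* 22 (2005).

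[11] D. Dold, Global dynamics of asymptotically locally AdS spacetimes with negative mass, arXiv:1711.06700.

[12] N. Gudapati, *On the Cauchy Problem for Energy Critical Self-Gravitating Wave Maps*, dissertation, Freie Universität Berlin (2013), arXiv:1311.4495.

[13] C. Huneau, A. Stingo, Z. Wyatt, The global stability of the Kaluza–Klein spacetime, preprint (2023).

[14] J. Luk, S.-J. Oh, S. Yang, Solutions to the Einstein-scalar-field system in spherical symmetry with large bounded variation norms, *Ann. PDE* 4 (2018).

[15] O. Sarbach, L. Lehner, No naked singularities in homogeneous, spherically symmetric bubble spacetimes?, *Phys. Rev. D* 69 (2004).

[16] O. Sarbach, L. Lehner, Critical bubbles and implications for critical black strings, *Phys. Rev. D* 71 (2005).

[17] H. Shinkai, T. Shiromizu, Fate of Kaluza–Klein bubble, *Phys. Rev. D* 62 (2000).

[18] K. S. Thorne, Energy of infinitely long, cylindrically symmetric systems in general relativity, *Phys. Rev.* 138 (1965).

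[19] E. Witten, Instability of the Kaluza–Klein vacuum, *Nucl. Phys. B* 195 (1982).
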